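\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\BB}{\mathbb B}
\newcommand{\MM}{\mathbb M}
\newcommand{\VV}{\mathbb V}
\newcommand{\HH}{\mathbb H}
\newcommand{\YY}{\mathbb Y}
\newcommand{\UU}{\mathbb U}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\hat{\mathcal O}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\Gm}{\hat{\mathbb G}_m}
\newcommand{\Bs}{\mathcal B^{s}}
\newcommand{\Bps}{\mathcal B^{ps}}
\newcommand{\Rep}{\mathrm{Rep}}
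\newcommand{\Higgs}{\mathrm{Higgs}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\et}{\text{\'et}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Eq}{Eq}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title{The essential image of the Deninger--Werner functor and Higgs bundles on singular rigid analytic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
W\"urthen attached $p$-adic representations of the fundamental group to vector bundles with numerically flat reduction on a proper rigid analytic variety over $\C_p$, and proved that this functor is fully faithful on seminormal varieties. We show that, once the reduction is allowed to appear on a finite \'etale cover, the functor is an equivalence onto the representations whose Higgs field vanishes on the smooth locus. Essential surjectivity needs no condition on the singularities at all.

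On a seminormal variety we then extend the inverse functor to all representations. The result is a fully faithful functor to Higgs bundles on the singular variety itself, although general $v$-bundles do not come from such Higgs bundles.
\end{abstract}

\tableofcontents

\section{Introduction}

Over the complex numbers, non-abelian Hodge theory attaches a Higgs bundle to each representation of the fundamental group of a projective manifold. Among the semisimple representations, the unitary ones are those with zero Higgs field \cite{Sim}. Greb, Kebekus, Peternell and Taji carried the theory over to varieties with klt singularities \cite{GKPT}. The main difficulty there is to descend vector bundles from a resolution.

The $p$-adic theory goes back to Faltings \cite{Fa} and to Deninger and Werner \cite{DW1,DW2}. Let $X$ be a proper connected rigid analytic variety over $\C_p$, and let $\Rep(X)$ be the category of continuous finite dimensional $\C_p$-representations of its \'etale fundamental group. Let $\Bs(X)$ be the category of vector bundles which extend to a vector bundle with numerically flat special fiber on some formal model of $X$. W\"urthen constructed an exact tensor functor
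\[
DW:\Bs(X)\to\Rep(X)
\]
and proved that it is fully faithful if $X$ is seminormal \cite[Theorem 1.1]{W}. Mann and Werner extended it to bundles on a normal variety which acquire such a model on a proper cover \cite{MW}.

Constructions in the opposite direction are available when $X$ is smooth. A representation $\rho$ defines a vector bundle $V_\rho$ on the $v$-site. Rodr\'iguez Camargo equips every $v$-bundle on a smooth variety with a canonical Higgs field, which vanishes exactly when the bundle is analytic \cite{RC}. Heuer shows that $v$-bundles and Higgs bundles on a smooth proper variety are equivalent \cite{Heu}. The Higgs bundles that come from representations are described by Xu for curves \cite{Xu}, in terms of their reduction on finite covers, and by Heuer, Mann and Werner for abeloids \cite{HMW}.

The aim of this article is to invert $DW$ on singular varieties. Let $\Bps(X)$ be the category of vector bundles whose pullback to some connected finite \'etale cover $X'$ lies in $\Bs(X')$. Let $\Rep^0(X)$ be the category of those $\rho$ for which the canonical Higgs field of $V_\rho$ vanishes on the smooth locus of $X_{red}$. This can be tested on one small polydisc in each irreducible component, so it involves no condition at the singular points.

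\begin{thm}\label{A}
Let $X$ be a proper connected rigid analytic variety over $\C_p$, with arbitrary singularities and possibly non-reduced.
\begin{enumerate}
\item[(i)] The functor $DW$ extends to an exact tensor functor
\[
DW:\Bps(X)\to\Rep^0(X),
\]
which has an exact tensor right inverse. In particular it is essentially surjective.
\item[(ii)] If $X$ is seminormal, this functor is an equivalence of categories. More precisely, let $X$ be reduced with seminormalization $\sigma:X^{sn}\to X$. Then $DW$ is an equivalence if and only if $H^0(X,E\otimes(\sigma_*\cO_{X^{sn}}/\cO_X))=0$ for all $E\in\Bps(X)$.
\item[(iii)] Every $\rho\in\Rep^0(X)$ with values in $1+p^{2r+2}M_r(\cO_{\C_p})$ comes from $\Bs(X)$ itself.
\end{enumerate}
\end{thm}

The finite \'etale covers cannot be avoided. On a Tate curve, the line bundles with numerically flat reduction lie in the subgroup $\cO_{\C_p}^\times$ of $\mathrm{Pic}^0=\C_p^\times/q^\Z$, which misses some torsion points.

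Theorem \ref{A} leaves out the representations with non-zero Higgs field. Our second result covers them as well. By a Higgs bundle on a seminormal variety $X$ we mean a vector bundle $E$ on $X$ with an integrable field $\theta:E\to E\otimes\Omega^1_h$, where $\Omega^1_h$ is the sheaf of $h$-differentials (Definition \ref{defhiggs}).

\begin{thm}\label{B}
Let $X$ be a proper connected seminormal rigid analytic variety over $\C_p$. There is a fully faithful exact tensor functor
\[
\HH:\Rep(X)\to\Higgs(X)
\]
with the following properties.
\begin{enumerate}
\item[(i)] One has $\HH(DW(E))\cong(E,0)$, naturally in $E\in\Bps(X)$. The Higgs field of $\HH(\rho)$ is zero if and only if $\rho$ lies in the essential image of $\Bps(X)$.
\item[(ii)] The functor commutes with pullback to the resolution $Y_0\to X$ chosen in Section \ref{spread}. If $X$ is normal, a Higgs bundle on $X$ comes from a representation if and only if its pullback to $Y_0$ does.
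\end{enumerate}
\end{thm}

As in the smooth case, $\HH$ depends on an exponential and on lifts to $B_{dR}^+$. We do not address Faltings's question whether the image can be described by semistability and Chern classes. Part (ii) only reduces the description of the image from normal varieties to smooth ones.

Neither theorem follows from the smooth case by $v$-descent. On the cone over a plane quartic there is a $v$-bundle with vanishing Higgs field which is not a vector bundle (Example \ref{cone}). What distinguishes the bundles $V_\rho$ is that they lift to $\BB_{dR}^+$-local systems. The main step towards Theorem \ref{A} is the following statement, in which $X$ need not be proper.

\begin{thm}\label{local}
Let $X$ be any rigid analytic variety over $\C_p$. A $v$-bundle on $X$ which has vanishing Higgs field and lifts to a $\BB_{dR}^+$-local system comes from an analytic vector bundle.
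\end{thm}

The reason is that the lift induces a flat connection on every smooth variety over $X$. The connection extends a trivialization along a fiber of a resolution to the formal neighbourhood of that fiber. For Theorem \ref{B} the lift only gives a $t$-connection, whose horizontal sections have poles at $t=0$. We replace them by the unique bases in which the connection matrix does not depend on $t$. This makes sense only if the infinitesimal fibers of the resolution are lifted to $B_{dR}^+$ as constant families. We arrange this with a section $\C_p\to B_{dR}^+$ that is continuous on all affinoid subalgebras.

Section 2 collects known facts on $v$-bundles and constructs this section. Section 3 proves Theorem \ref{local}. In Section 4 we build formal models with the help of Ax's lemma and deduce Theorem \ref{A}. Section 5 proves Theorem \ref{B}.

\section{Preliminaries}

\subsection{Notation}

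We write $C=\C_p$, with $|p|=1/p$, and $K\subset C$ for the completed maximal unramified extension of $\Q_p$. A variety is a separated adic space of finite type over $\Spa(C,\cO_C)$. Points are $C$-points unless we say otherwise. A \emph{smooth variety over $X$} is a morphism $Y\to X$ with $Y$ smooth over $C$. We freely use resolution and principalization \cite{Te1,Te2}, Kiehl's finiteness theorem, the theorem on formal functions, and GAGA over an affinoid base.

Fix a compatible system $\varepsilon$ of primitive $p$-power roots of unity, which trivializes all Tate twists. Put $t=\log[\varepsilon]$, $B=B_{dR}^+$ and $B_m=B/t^m$.

\subsection{The $v$-site of a rigid analytic variety}

Let $\nu:X_v\to X_{\et}$ be the projection from the $v$-site \cite{Sch2}, and let $\hO$ be the structure sheaf of $X_v$. Proper surjections are $v$-covers, and $X$, $X_{red}$ and $X^{sn}$ have the same $v$-site. A \emph{$v$-bundle} is a finite locally free $\hO$-module. Put $\BB_m=\BB_{dR}^+/t^m$, so that $\BB_1=\hO$. A \emph{$\BB_{dR}^+$-local system} $\MM$ is a compatible system of finite locally free $\BB_m$-modules. We call it a lift of the $v$-bundle $\MM/t$.

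A \emph{chart} is a smooth affinoid $U=\Spa R$ with a map $(T_1,\dots,T_d)$ to the unit torus which is a composite of rational embeddings and finite \'etale maps. Adjoining $p^n$-th roots of the $T_i$ gives charts $U_n=\Spa R_n$. Their limit is an affinoid perfectoid cover $U_\infty=\Spa R_\infty$ of $U$ with group $\Gamma=\{\gamma^a: a\in\Z_p^d\}$. The chart has a unique lift $\UU_m$ which is \'etale over the torus over $B_m$. The rule $T_i\mapsto[T_i^\flat]$ defines an embedding $u_0:\cO(\UU_m)\to\BB_m(U_\infty)$, and likewise for each $U_n$. With $\partial_i=T_i\,\partial/\partial T_i$ one has
\begin{equation}\label{gamma}
\gamma^a u_0(f)=u_0\bigl(\exp(t\,a\cdot\partial)f\bigr),\qquad f\in\cO(\UU_m).
\end{equation}

We need the following known results. Here $\underline C$ denotes the sheaf of continuous $C$-valued functions.

\begin{thm}\label{known}
\begin{enumerate}
\item[(i)] \cite[Theorem 8.2.3]{KL} If $X$ is seminormal, then $\nu_*\hO=\cO_X$. Hence $\nu^*$ is fully faithful on vector bundles.
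\item[(ii)] \cite[Theorem 3.17]{Sch1}, \cite[Corollary 3.13]{W}, \cite{MW} If $X$ is proper, the groups $H^i(X_{\et},\F_p)$ are finite and $H^i(X_v,\underline C)=H^i(X_v,\hO)$. If $X$ is also connected, $\rho\mapsto V_\rho$ is a fully faithful exact tensor functor from $\Rep(X)$ to $v$-bundles.
\item[(iii)] \cite[Proposition 3.23]{Sch1}, \cite[Theorem 1.0.3]{RC} Let $Y$ be smooth. Then $R^i\nu_*\hO=\Omega^i_Y$, compatibly with products and pullback. Every $v$-bundle $V$ on $Y$ has a canonical Higgs field $\theta_V:V\to V\otimes\Omega^1_Y$, compatible with pullback. It is zero if and only if $V=\nu^*E$ for a vector bundle $E$.
\item[(iv)] (Decompletion; \cite{Fa}, \cite[\S\S 2--3]{RC}) Let $V$ be a $v$-bundle on a smooth $Y$. Then $Y$ has an \'etale cover by charts on which $V(U_\infty)=M\otimes_RR_\infty$, where $M$ is a finite free $R$-module with a continuous $R$-linear action of $\Gamma$. For every such module $M$ and all large $n$,
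\[
H^*(\Gamma,M\otimes_RR_\infty/R_n)=0.
\]
\end{enumerate}
\end{thm}

We normalize signs so that $d\log T_i$ corresponds to the cocycle $\gamma^a\mapsto a_i$, and so that $\theta_V=\sum\theta_i\,d\log T_i$ if $\gamma^a$ acts on $M$ by $\exp(a\cdot\theta)$ for small $a$.

\begin{lem}\label{points}
\begin{enumerate}
\item[(i)] A section of a $v$-bundle on a variety $X$ is zero if it vanishes at all points. If $X$ is smooth and connected, it suffices that it vanishes on a non-empty open subset.
\item[(ii)] Let $f:Y\to X$ be proper and surjective. A morphism $f^*V\to f^*V'$ whose fiber at each point $y$ depends only on $f(y)$ descends to $X$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i) we may assume that $X$ is smooth, by resolution. By Theorem \ref{known}(iv) a section is \'etale locally an element of $M\otimes R_n$, that is, a tuple of analytic functions. Both claims follow. For (ii), apply (i) on $Y\times_XY$.
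\end{proof}

\begin{defn}
A $v$-bundle $V$ on $X$ has \emph{vanishing Higgs field} if $\theta_V=0$ on the smooth locus of $X_{red}$.
\end{defn}

\begin{lem}\label{vanish}
Suppose that $\theta_V$ is zero on an open subset of the smooth locus of $X_{red}$ which meets every irreducible component. Then the pullback of $V$ to any smooth variety $Y$ over $X$ is an analytic vector bundle.
\end{lem}

\begin{proof}
By Lemma \ref{points}(i) the Higgs field vanishes on a resolution $Y_0$ of $X_{red}$. It then vanishes on a resolution $Y'$ of $(Y\times_XY_0)_{red}$. The proper surjection $Y'\to Y$ is generically smooth \cite[\S 2]{BH}. So the Higgs field of $V|_Y$ vanishes on a non-empty open subset of each connected component, and hence everywhere.
\end{proof}

\subsection{Lifting to $B_{dR}^+$}

An \emph{affinoid subalgebra} of $C$ is the image of a continuous $K$-homomorphism from a $K$-affinoid algebra to $C$. We give it its affinoid topology. These subalgebras form a directed system with continuous inclusions, and their union is $C$.

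\begin{prop}\label{section}
The projection $B\to C$ has a $K$-algebra section $s:C\to B$ whose restriction to every affinoid subalgebra is continuous.
\end{prop}

\begin{proof}
Consider the $C$-vector space $\varinjlim_A\Omega^1_{A/K}\otimes_AC$, formed with continuous differentials. Choose elements $c_i\in\cO_C$, $i\in I$, whose differentials form a basis. Call $A$ \emph{special} if, for some finite $J\subset I$, the $c_j$ with $j\in J$ lie in $A$ and define an \'etale map from $\Spa A$ to the closed polydisc $\mathbb D^J$ over $K$.

We claim that every $A$ lies in a special subalgebra. Choose $A'\supset A$ and a finite set $J$ such that the $c_j$, $j\in J$, are power bounded elements of $A'$, and such that the image of $\Omega^1_{A/K}$ in $\Omega^1_{A'/K}\otimes C$ lies in the span of the $dc_j$. The $dc_j$ are independent there. Since $A'\subset C$, both statements hold over the fraction field of $A'$. So there are a non-empty Zariski open $S\subset\Spa A'$ and $w_1,\dots,w_e\in A'$ such that
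\[
(c_J,w):S\to\mathbb D^J\times\mathbb A^e
\]
is \'etale and the elements of $A$ have zero differential relative to $\mathbb D^J$.

The inclusion $A'\subset C$ is a $C$-point $\iota$ of $S$. In the fiber of $S_C\to\mathbb D^J_C$ through $\iota$, the elements of $A$ are constant on a small polydisc around $\iota$. As $\overline K$ is dense in $C$, this polydisc contains a point $y$ with $w(y)\in\overline K^e$. The fiber of $w:S\to\mathbb A^e$ over the corresponding closed point is \'etale over $\mathbb D^J$. Let $\Spa A''$ be a connected affinoid open of this fiber through which $y$ factors. The map $y:A''\to C$ is injective: otherwise its image would have dimension less than $|J|$, and the $dc_j$ would be dependent. Its image is therefore special. It contains $A$, because $y$ and $\iota$ agree on $A$. This proves the claim.

Now lift each $c_i$ to $A_{\inf}$. This gives continuous maps $\cO(\mathbb D^J)\to B$. By \'etaleness they extend uniquely to continuous lifts $A\to B$ of the inclusions of the special subalgebras. If $A\subset A'$ are special with index sets $J$ and $J'$, then $J\subset J'$, so the lifts are compatible by uniqueness. Their union is $s$.
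\end{proof}

We fix $s$ from now on. It identifies $B$ with $C[[t]]$ as an abstract ring.

\begin{prop}\label{liftrep}
Let $X$ be proper and connected. For every $\rho\in\Rep(X)$, the representation $\rho\otimes_{C,s}B$ is continuous. Hence $V_\rho$ has a lift $\MM_\rho$, which is functorial in $\rho$ and compatible with tensor products.
\end{prop}

\begin{proof}
It suffices to show that $\rho$ factors continuously through $GL_r(A)$ for an affinoid subalgebra $A$. Let $H$ be the open subgroup $\rho^{-1}(1+p^2M_r(\cO_C))$. Then $\rho(H)$ is a pro-$p$ group. The group $\Hom(H,\F_p)$ is finite, by Theorem \ref{known}(ii) for the cover defined by $H$. So $\rho(H)$ has finitely many topological generators $g_1,\dots,g_k$.

Choose $A$, with ring of definition $A_0$, such that $g_j\in1+p^2M_r(A_0)$ and such that $GL_r(A)$ contains the images of coset representatives of $H$. Modulo each $p^nA_0$, the $g_j$ generate a finitely generated nilpotent torsion group, which is finite. So the closed subgroup $G\subset GL_r(A_0)$ that they generate is compact. The continuous injection $G\to GL_r(C)$ is then a homeomorphism onto $\rho(H)$. Thus $\rho$ takes values in $GL_r(A)$ and is continuous on $H$ for the affinoid topology.
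\end{proof}

\section{Vector bundles attached to $\BB_{dR}^+$-local systems}

\subsection{The Bockstein connection}

A \emph{flat bundle} on a smooth variety is a vector bundle with an integrable connection. The next lemma is a version with coefficients of the familiar description of the de Rham differential as a Bockstein map (compare \cite{BMS}).

\begin{lem}\label{bock}
Let $Y$ be smooth, let $E$ be a vector bundle on $Y$, and let $\MM$ be a lift of $\nu^*E$. Then $E$ carries an integrable connection which is natural in $\MM$ and compatible with pullback and tensor products.
\end{lem}

\begin{proof}
By the projection formula, $R^i\nu_*\nu^*E=E\otimes\Omega^i_Y$. The sequence
\[
0\to\nu^*E\xrightarrow{\,t\,}\MM/t^2\to\nu^*E\to0
\]
therefore has boundary maps $\beta:E\otimes\Omega^i_Y\to E\otimes\Omega^{i+1}_Y$. Using $\MM/t^3$, one sees that $\beta$ factors through $R^{i+1}\nu_*(\MM/t^2)$, so $\beta^2=0$. Boundary maps satisfy the graded Leibniz rule for cup products. For the trivial local system, \eqref{gamma} shows that $\beta=d$ on functions, and hence on all forms. So $\beta$ is the de Rham complex of an integrable connection on $E$. The compatibilities follow from those of boundary maps.
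\end{proof}

\subsection{Descent of flat bundles}

It is a known principle that flat bundles descend along proper covers; see \cite{ABLRS} for a general form. We give a direct proof of the version we need.

\begin{prop}\label{flatdesc}
Let $X$ be a variety. Suppose given a flat bundle $E_Y$ on every smooth variety $Y$ over $X$, together with transitive pullback isomorphisms. Write $W_x$ for the vector space attached to a point $x$. Then there is a vector bundle $E$ on $X$ with isomorphisms of completed stalks
\[
E^\wedge_x\cong W_x\otimes\hO_{X,x}
\]
and with the following property. Every affinoid open of $X$ has a smooth proper cover $Y$ with an isomorphism $E|_Y\cong E_Y$ that induces the identity of $W_x$ at all points above $x$. The construction is functorial, exact and compatible with tensor products.
\end{prop}

Here $\hO_{X,x}$ is the completed local ring, and a smooth proper cover is a proper surjection from a smooth variety.

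\begin{proof}
Let $U\subset X$ be an affinoid open. Embed it as a nowhere dense closed subspace of a smooth affinoid $P$. Let $\pi:P'\to P$ be a composite of blow-ups in smooth centers such that the reduced preimage of $U$ is a simple normal crossings divisor $D=\bigcup D_i$.

\emph{A bundle on the completion of $P'$.} A flat bundle on a smooth closed subvariety of $P'$ extends uniquely to a flat bundle on the formal completion along that subvariety, by Taylor's formula. Let $F_i$ and $F_{ij}$ be the extensions of $E_{D_i}$ and $E_{D_i\cap D_j}$. By uniqueness, $F_{ij}$ is the completion of both $F_i$ and $F_j$. Put
\[
F^{(n)}=\ker\Bigl(\prod_iF_i|_{nD_i}\to\prod_{i<j}F_{ij}|_{nD_i\cap nD_j}\Bigr).
\]
At a point $y\in D$, horizontal sections identify the completed stalks of all $F_i$ and $F_{ij}$ defined at $y$ with $W_{\pi(y)}\otimes\hO_{P',y}$, compatibly with the maps above. The corresponding kernel for the structure sheaf is $\cO_{nD}$, as one checks on monomials. Hence the $F^{(n)}$ form a vector bundle $F$ on the completion of $P'$ along $D$, with
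\begin{equation}\label{stalk}
F^\wedge_y=W_{\pi(y)}\otimes\hO_{P',y}.
\end{equation}

The construction commutes with pullback along any morphism $g:(P'',D'')\to(P',D)$ of two such pairs which respects the maps of the divisors to $X$. Indeed, each component $D''_k$ maps into some $D_i$, and $g^*F_i\cong F''_k$ by uniqueness. These isomorphisms respect \eqref{stalk}, so they are independent of $i$ and glue.

\emph{Descent to $U$.} Let $\Lambda$ be the completion of $\cO(P)$ along $U$. By GAGA and Grothendieck's existence theorem, $F$ is a vector bundle on the projective $\Lambda$-scheme obtained from $P'$. Let $M_P$ be its finite $\Lambda$-module of sections. It does not depend on $P'$, since any two choices are dominated by a third and $g_*\cO_{P''}=\cO_{P'}$ for a proper birational $g$.

Given a point $x\in U$, choose $P'$ so that the fiber over $x$ is a union of some of the $D_i$. On these, $E_{D_i}$ is the constant flat bundle $W_x\otimes\cO$. So $F=W_x\otimes\cO$ on the completion along the fiber. The theorem on formal functions gives
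\[
(M_P)^\wedge_x=W_x\otimes\hO_{P,x}.
\]
The maximal ideals of $\Lambda$ are the points of $U$. Thus $M_P$ is projective and $\pi^*M_P=F$. Let $E_U$ be the restriction of $M_P$ to $U$. It has the required completed stalks, and its pullback to $D_i$ is $E_{D_i}$. So $Y=\coprod D_i$ is a cover as required.

\emph{Gluing.} Given $U_1\subset P_1$ and $U_2\subset P_2$, the intersection $U_1\cap U_2$ is closed in $P_1\times P_2$. The two projections lift to suitable blow-ups. So they induce maps $M_{P_k}\to M_{P_1\times P_2}$ which respect the descriptions of the completed stalks. On $U_1\cap U_2$ these maps are therefore isomorphisms. The resulting identifications of $E_{U_1}$ and $E_{U_2}$ satisfy the cocycle condition, because they do so on completed stalks. This defines $E$. Functoriality is clear, and exactness and compatibility with tensor products can be checked on completed stalks.
\end{proof}

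\begin{proof}[Proof of Theorem \ref{local}]
Let $V$ have vanishing Higgs field and a lift $\MM$. By Lemma \ref{vanish}, $V|_Y=\nu^*E_Y$ for every smooth variety $Y$ over $X$. Lemma \ref{bock} makes the $E_Y$ into a compatible system of flat bundles with $W_x=V_x$. Let $E$ be the bundle given by Proposition \ref{flatdesc}. On the covers provided there, $\nu^*E$ and $V$ are isomorphic by a map which is the identity on fibers. By Lemma \ref{points}, these isomorphisms descend and glue to $\nu^*E\cong V$.
\end{proof}

The proof shows that $\MM\mapsto E$ is an exact tensor functor, and that the isomorphism $\nu^*E\cong\MM/t$ is natural. The existence of a lift cannot be dropped.

\begin{exa}\label{cone}
Let $X\subset\mathbb P^3$ be the cone over a smooth plane quartic $Z$, and let $f:Y\to X$ be the blow-up of the vertex $x$. We identify the exceptional curve with $Z$. Then $R^1f_*\cO(-Z)=H^1(Z,\cO(1))$ is non-zero and injects into $R^1f_*\cO$. For large $N$, Serre vanishing lets us lift a non-zero element to $H^1(Y,f^*\cO(N)(-Z))$. This gives an extension
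\[
0\to f^*\cO(N)\to F\to\cO_Y\to0
\]
which splits on $Z$, but not on the preimage of any neighbourhood of $x$.

The reduced space of $Y\times_XY$ is the union of the diagonal and $Z\times Z$, glued along $Z$. So a trivialization of $F|_Z$ descends $\nu^*F$ to a $v$-bundle $V$ on $X$, which has vanishing Higgs field. If $V$ were $\nu^*E$, then $F=f^*E$. The map $F\to\cO_Y$ would come from a surjection $E\to\cO_X$, which splits near $x$. This is a contradiction.
\end{exa}

\section{The Deninger--Werner correspondence for singular varieties}

\subsection{Models with trivial reduction}

To pass from representations to formal models we use a vector-valued form of Ax's lemma. It matters that the constant is independent of the field.

\begin{lem}\label{ax}
Let $L$ be a complete valued extension of $C$, with completed algebraic closure $L'$ and absolute Galois group $G$. Let $W$ be an $L$-vector space of dimension $r$. Suppose that $W\otimes L'$ carries a $G$-invariant norm which has an orthonormal basis. Let $\delta>0$, and let $z\in W\otimes L'$ satisfy $\|gz-z\|\le\delta$ for all $g\in G$. Then there is $w\in W$ with $\|z-w\|\le p^{2r}\delta$.
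\end{lem}

\begin{proof}
For $r=1$ this is Ax's theorem \cite{Ax}, whose constant is $p^{p/(p-1)^2}\le p^2$. In general, choose a line $W_1\subset W$ and apply induction to $W/W_1$ with the quotient norm. We get $z=w+z_1+\eta$ with $w\in W$, $z_1\in W_1\otimes L'$ and $\|\eta\|\le p^{2r-2}\delta$. Then $\|gz_1-z_1\|\le p^{2r-2}\delta$ for all $g$. The case $r=1$, applied to $z_1$, finishes the proof.
\end{proof}

For the rest of this section $X$ is proper and connected.

\begin{prop}\label{model}
Let $E$ be a vector bundle with $\nu^*E\cong V_\rho$, where $\rho$ takes values in $1+p^{2r+2}M_r(\cO_C)$. Then $E$ extends to a vector bundle on a formal model of $X$ which is trivial modulo $p$.
\end{prop}

\begin{proof}
On the universal profinite \'etale cover $\tilde X$, the bundle $\nu^*E$ has a basis $b$ on which $\pi_1(X)$ acts through $\rho$. Let $x$ be any point of the adic space $X$, with completed residue field $L$. Choose a geometric point $\tilde x$ of $\tilde X$ above $x$ with values in $L'$. The Galois group of $L$ moves $b(\tilde x)$ by matrices in the image of $\rho$. So the norm on $E\otimes L'$ with orthonormal basis $b(\tilde x)$ is invariant, and Lemma \ref{ax} applies to each basis vector with $\delta=p^{-2r-2}$.

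Functions defined near $x$ have dense image in $L$. Hence there is an $r$-tuple $w$ of sections of $E$ near $x$ such that $w=bh$ with $|h(\tilde x)-1|\le p^{-2}$ for the norm of $L'$. The locus $|h-1|\le|p|$ in $\tilde X$ is open and stable under $\pi_1(X)$. It contains $\tilde x$, even if $x$ has higher rank, because $(h(\tilde x)-1)/p$ is topologically nilpotent. It is therefore the preimage of a neighbourhood of $x$.

We obtain a finite cover of $X$ by quasi-compact opens $U_i$ on which $E$ is trivial, with transition matrices $1+pa_{ij}$ and $a_{ij}\in M_r(\cO^+(U_i\cap U_j))$. The entries of the $a_{ij}$ are morphisms to the closed unit disc. By Raynaud's theory there is an admissible formal model of $X$ on which the $U_i$ come from formal opens and all these morphisms extend. The matrices $1+pa_{ij}$ define the desired bundle on it.
\end{proof}

\begin{cor}\label{ps}
A vector bundle $E$ lies in $\Bps(X)$ if and only if $\nu^*E\cong V_\rho$ for some $\rho\in\Rep(X)$.
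\end{cor}

\begin{proof}
If $\nu^*E\cong V_\rho$, then Proposition \ref{model} applies on a finite \'etale cover, by continuity of $\rho$. Conversely, let $\pi:X'\to X$ be a connected finite \'etale cover with $\pi^*E\in\Bs(X')$. By \cite[Theorem 1.2 and Lemma 3.12]{W}, applied to $X'_{red}$, we have $\nu^*\pi^*E\cong V_{\rho'}$ with $\rho'=DW(\pi^*E)$. So $\nu^*E$ is a direct summand of $\pi_*V_{\rho'}=V_{\mathrm{Ind}\,\rho'}$. By Theorem \ref{known}(ii), it comes from a direct summand of $\mathrm{Ind}\,\rho'$.
\end{proof}

\subsection{The essential image}

\begin{proof}[Proof of Theorem \ref{A}]
By Corollary \ref{ps} and Theorem \ref{known}(ii), the rule $V_{DW(E)}=\nu^*E$ defines an exact tensor functor on $\Bps(X)$. It extends W\"urthen's functor by \cite[Lemma 3.12]{W}. It takes values in $\Rep^0(X)$ by Theorem \ref{known}(iii).

Let $\rho\in\Rep^0(X)$. Theorem \ref{local}, applied to the lift $\MM_\rho$ of Proposition \ref{liftrep}, gives a vector bundle $E_\rho$ with $\nu^*E_\rho\cong V_\rho$. It lies in $\Bps(X)$ by Corollary \ref{ps}. So $\rho\mapsto E_\rho$ is an exact tensor right inverse of $DW$. This proves (i), and (iii) now follows from Proposition \ref{model}.

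For (ii), put $Q=\sigma_*\cO_{X^{sn}}/\cO_X$. By Theorem \ref{known}(i) and (ii),
\[
\Hom(DW(E_1),DW(E_2))=H^0(X,E_1^\vee\otimes E_2\otimes\sigma_*\cO_{X^{sn}}).
\]
So $DW$ is fully faithful, and then an equivalence, exactly when $H^0(E)=H^0(E\otimes\sigma_*\cO_{X^{sn}})$ for all $E\in\Bps(X)$. This holds if all $H^0(E\otimes Q)$ vanish, in particular if $X$ is seminormal.

Conversely, let $DW$ be fully faithful and let $q\in H^0(E\otimes Q)$. The boundary of $q$ is the class of an extension $0\to E\to E'\to\cO_X\to0$ which splits on $X^{sn}$. So $\nu^*E'$ splits, and $E'\in\Bps(X)$ by Corollary \ref{ps}. By full faithfulness the extension splits on $X$. Thus $q$ lifts to $H^0(E\otimes\sigma_*\cO_{X^{sn}})=H^0(E)$, and so $q=0$.
\end{proof}

In particular, seminormality is necessary for full faithfulness on a reduced curve. Proposition \ref{liftrep} and Lemma \ref{bock} also give the following, with no algebraicity assumption on $X$.

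\begin{cor}
If $X$ is smooth, the bundles in $\Bps(X)$ carry integrable connections which are compatible with all morphisms and with tensor products.
\end{cor}

\section{Higgs bundles attached to representations}

\subsection{$t$-connections on smooth proper varieties}

Let $Y$ be smooth and proper, with a lift $\YY=(\YY_m)$ to a compatible system of smooth adic spaces over the $B_m$. A \emph{$t$-connection} on $\YY_m$ is a vector bundle $\cE$ with a $B_m$-linear map $\nabla:\cE\to\cE\otimes\Omega^1$ such that
\[
\nabla(fw)=f\nabla w+t\,w\otimes df,
\]
and whose components $\nabla_i$ along the forms $d\log T_i$ of a chart commute. For $m=1$ this is a Higgs bundle.

Let $\Gm$ be the $v$-sheaf of functions $\kappa$ with $\kappa-1$ topologically nilpotent. The logarithm $\Gm\to\hO$ is surjective with kernel $\mu_{p^\infty}$. Fix a continuous homomorphism $\Exp:C\to1+\mathfrak m_C$ with $\log\circ\Exp=\mathrm{id}$. It exists because $1+\mathfrak m_C$ is divisible.

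\begin{prop}\label{RH}
There are equivalences $\VV$ from $t$-connections on $\YY_m$ to finite locally free $\BB_m$-modules on $Y_v$. They are compatible with reduction in $m$ and, transitively, with pullback along morphisms of lifts. If $Y$ is a point, $\VV$ is the identity. For $m=1$ it is an exact tensor functor, and $\VV(E,0)=\nu^*E$.
\end{prop}

For $m=1$ such an equivalence is Heuer's theorem \cite{Heu}, and we follow his idea of twisting on the spectral variety. The torsor of lifts used below is the Higgs--Tate torsor of \cite{AGT}. Our way of exponentiating it is modelled on the Simpson gerbe of Bhatt and Zhang; see \cite{Bh}. For $m>1$, sheafified, nilpotent and small versions are proved in \cite{Yu}, \cite{LMNQ} and \cite{LMNQW}, and a stack-theoretic version in \cite{ALRS}. We need the statement without smallness and with its functoriality, so we include a proof.

\begin{proof}
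Let $(\cE,\nabla)$ be a $t$-connection with reduction $(E,\theta)$. Choose a reduced closed subspace $\Sigma\subset T^*Y$, finite over $Y$, which contains the joint eigenvalues of $\theta$. On a chart we write cotangent vectors as $\sum\xi_i\,d\log T_i$, and we lift the $T_i$ to $\YY$.

Let $S\to Y$ be affinoid perfectoid. A \emph{lift} of this map is a compatible system $u$ of $B_k$-morphisms $\Spa\BB_k(S)\to\YY_k$ extending it. Over a chart lifts exist, and two lifts differ by a unique vector $v=v(u,u')\in\BB_{dR}^+(S)^d$, given by
\[
u'(T_i)=u(T_i)\exp(tv_i).
\]
Modulo $t$, the vector $v$ is a tangent vector independent of the chart. So $v\cdot\xi$ is a well-defined function on $\Sigma_S=\Sigma\times_YS$. For each $\kappa\in\Gm(\Sigma_S)$ with $\log\kappa=v\cdot\xi$ we shall construct an isomorphism
\[
\tau(u,u',\kappa):u'^*\cE\to u^*\cE .
\]

\emph{Step 1: geometric points.} Let $S$ be a geometric point $y$, and put $B'=\BB_m(S)$. Consider $B'$-valued functions on the set of lifts of $y$. Let $\cD$ be the $B'$-algebra generated by the functions $f^\natural:u'\mapsto(u'(f)-u(f))/t$, where $f$ is a function on $\YY$ near $y$. It is independent of $u$ and functorial in $\YY$. By Taylor's formula, $\cD=B'[v_1,\dots,v_d]$.

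The pullback $\cE_\cD$ of $\cE$ carries an ordinary integrable connection: if $\nabla w=\sum w_j\otimes df_j$, it sends $w$ to $\sum w_j\otimes df_j^\natural$. In a chart, $\partial/\partial v_i$ acts on sections of $\cE$ by $\nabla_i$, and we denote its action on $\cE_\cD$ by $\nabla_i$ as well.

Let $N\subset\cE_\cD$ be the $B'$-span of the elements $(tv)^\alpha w$, where $w$ is a section of $\cE$. It is stable under the $\nabla_i$. Its length is at most a number $\ell$ which depends only on $d$, $m$ and the rank. Since $N$ generates $\cE_\cD$ over $\cD$, the $\nabla_i$ act locally finitely. On each quotient $t^k\cE_\cD/t^{k+1}\cE_\cD=E_y[v]$ they act by $\partial/\partial v_i+\theta_i$. Taking generalized eigenspaces therefore gives a decomposition into subconnections
\[
\cE_\cD=\bigoplus_{\lambda\in\Sigma_y}\cE_\lambda .
\]
It is the unique such decomposition that lifts the generalized eigenspace decomposition of $\theta_y$. So it is independent of the chart.

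Choose $g\in\cD$ with $dg\equiv\sum\lambda_i\,dv_i$ modulo $t$. Then $(\cE_\lambda,\nabla-dg)$ is a trivial connection. For $g=\tilde\lambda\cdot v$, with $\tilde\lambda$ a lift of $\lambda$, this holds because the $\nabla_i-\tilde\lambda_i$ are locally nilpotent. Any other $g$ differs from this one by a constant plus a nilpotent function, and the exponential of that function is a gauge transformation.

Let $\kappa_\lambda\in B'$ be the unique lift of $\kappa(\lambda)$ with logarithm $g(u')-g(u)$. On $\cE_\lambda$, define $\tau$ as $\kappa_\lambda$ times the parallel transport of $\nabla-dg$ from $u'$ to $u$. Adding a nilpotent function $h$ to $g$ multiplies $\kappa_\lambda$ by $\exp(h(u')-h(u))$ and the transport by the inverse of this. So $\tau$ is independent of $g$. By construction it is independent of the chart, multiplicative in $(u,u',\kappa)$, and compatible with pullback and with reduction in $m$. In a chart, with $v=v(u,u')$ regarded as a constant, it is given on $w\in\cE_\lambda$ by
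\begin{equation}\label{tau}
\tau(w(u'))=\kappa_\lambda\cdot\bigl(\exp(v\cdot(\nabla-\tilde\lambda))w\bigr)(u).
\end{equation}

\emph{Step 2: families.} Let $S$ be strictly totally disconnected. We claim that the maps of Step 1 come from an isomorphism over $S$. Sections of $\BB_m$ are determined by their values at geometric points. So the claim is local on $S$, and all the properties found in Step 1 will carry over.

Let $S$ map to a chart $U$, and let $J\subset\cO(\UU_m)[\xi]$ be the ideal of $\Sigma$, which contains $t$. The equation $\log\kappa=v\cdot\xi$ defines a $\mu_{p^\infty}$-torsor on $\Sigma_U\times\mathbb A^d$. Direct images of \'etale sheaves under finite maps commute with base change. So, locally on $S$, the map $S\to U\times\mathbb A^d$ given by $v$ factors through an \'etale affinoid $W$ such that $\kappa$ comes from a solution on $\Sigma_W$.

Lift $W$ to a space $\mathbb W$ \'etale over $\UU_m\times\mathbb A^d$. The logarithm is \'etale, so the solution lifts uniquely to $\cO(\mathbb W)[\xi]/J^\ell$. The pair $(u,v)$ extends uniquely to a map $\cO(\mathbb W)\to\BB_m(S)$ lifting $S\to W$. We obtain an element
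\[
\sum a_\alpha\xi^\alpha\in\BB_m(S)[\xi]/u(J)^\ell .
\]
At a geometric point, its component at $\lambda$ is $\kappa_\lambda\exp(v\cdot(\xi-\tilde\lambda))$, again by uniqueness. Also $u(J)^\ell$ kills $N$ when $\xi_i$ acts by $\nabla_i$. By \eqref{tau}, the map $w\mapsto\sum a_\alpha u^*(\nabla^\alpha w)$ therefore specializes to $w\mapsto\tau(u'^*w)$ at every geometric point. This proves the claim.

\emph{Step 3: the functor.} The cocycle $(u,u')\mapsto v(u,u')\cdot\xi$ defines an $\hO$-torsor $\mathcal A$ on $\Sigma_v$. Each lift $u$ over $S$ gives a section $[u]\in\mathcal A(\Sigma_S)$, and $[u']-[u]=v\cdot\xi$. Since $\Sigma$ is proper, Theorem \ref{known}(ii) in degrees $0$ and $1$ shows that $\mathcal A$ comes from a $\underline C$-torsor, unique up to unique isomorphism. Pushing this torsor out along $\Exp$ gives a $\Gm$-torsor $\mathcal P$ with a map $\log:\mathcal P\to\mathcal A$.

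For strictly totally disconnected $S\to Y$, consider the pairs $(u,q)$ with $q\in\mathcal P(\Sigma_S)$ and $\log q=[u]$. They exist, because $\Sigma\to Y$ is finite and so $\mu_{p^\infty}$-torsors on $\Sigma_S$ are trivial. Put
\[
\VV(\cE)(S)=u^*\cE,
\]
where the modules for two pairs $(u,q)$ and $(u',q')$ are identified by $\tau(u,u',q'/q)$. This defines a finite locally free $\BB_m$-module.

Let $\YY'\to\YY$ be a morphism of lifts, and let $\Sigma'\subset T^*Y'$ contain the image of $\Sigma\times_YY'$. The torsors $\mathcal A$ and $\mathcal A'$ have the same pullback to the proper space $\Sigma\times_YY'$. By uniqueness, so do $\mathcal P$ and $\mathcal P'$. Thus a pair for $Y'$ induces a pair for $Y$. This gives the pullback isomorphisms and their transitivity, and it shows that $\VV$ is independent of $\Sigma$. If $\Sigma$ is the zero section, then $\mathcal A$ is canonically trivial and we can take $q=1$. This gives the assertions on points and on $\VV(E,0)$.

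Exactness is clear. For tensor products let $m=1$, so that $u^*E=E_S$. Given $E_1,E_2$ with spaces $\Sigma_1,\Sigma_2$, let $\Sigma_3$ be the image of $\Sigma_1\times_Y\Sigma_2$ under addition. On this fiber product $\mathcal A_3=\mathcal A_1+\mathcal A_2$, and hence $\mathcal P_3=\mathcal P_1\mathcal P_2$. For three pairs $(u,q_k)$, the quotient $q_1q_2/q_3$ is a locally constant $\mu_{p^\infty}$-valued function on $(\Sigma_1\times_Y\Sigma_2)_S$. As in Step 2, it acts on $(E_1\otimes E_2)_S$ through the two commuting Higgs fields. By \eqref{tau}, this action is an isomorphism $\VV(E_1)\otimes\VV(E_2)\to\VV(E_1\otimes E_2)$ which is independent of the pairs. It is associative and symmetric, as one sees at geometric points.

\emph{Step 4: the functor is an equivalence.} Given a $\BB_m$-module $\MM$, the characteristic polynomial of $\theta_{\MM/t}$ has analytic coefficients by Theorem \ref{known}(i). So its joint eigenvalues lie in some $\Sigma$. Fix $\Sigma$ and $\mathcal P$. Then $\VV$ is a morphism of stacks on $Y_{\et}$ between the objects with eigenvalues in $\Sigma$, and we may work \'etale locally on a chart $U$.

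Replacing $U$ by $U_n$ multiplies the $\xi_i$ by $p^n$, so we may assume $|\xi_i|\le|p|^2$ on $\Sigma_U$. By \eqref{gamma} we have $v(u_0,\gamma^au_0)=a$. So the cocycle $\gamma^a\mapsto\exp(a\cdot\xi)$ defines a second $\Gm$-torsor with logarithm $\mathcal A$. It differs from $\mathcal P$ by a $\mu_{p^\infty}$-torsor on $\Sigma_U$, which is trivial \'etale locally on $U$. After localizing, there is thus a pair $(u_0,q_0)$ over $U_\infty$ with $\gamma^aq_0=\exp(a\cdot\xi)q_0$. Now \eqref{tau} gives
\begin{equation}\label{locform}
\VV(\cE)(U_\infty)=\cE(U)\otimes_{u_0}\BB_m(U_\infty),\qquad \gamma^a\text{ acting by }\exp(a\cdot\nabla)\otimes\gamma^a .
\end{equation}

For full faithfulness, put $\mathcal H=\mathcal Hom(\cE,\cE')$. A morphism $\VV(\cE)\to\VV(\cE')$ is a $\Gamma$-invariant element of $\mathcal H(U)\otimes\BB_m(U_\infty)$. By Theorem \ref{known}(iv) and induction on $m$, it lies in $\mathcal H(U_n)$ for some $n$. There $\gamma^a$ is the product of $\exp(a\cdot\nabla)$ and a deck transformation of $U_n$. Taking $a\in p^n\Z_p^d$ shows that the element is horizontal. It is then fixed by the deck transformations, so it is defined over $U$.

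For essential surjectivity, we show that locally $\MM(U_\infty)$ has a basis in which $\Gamma$ acts by matrices over $\cO(\UU_m)$. Modulo $t$ this is Theorem \ref{known}(iv); let $M$ be the module given there. Suppose we have such a basis modulo $t^k$, and lift it. The failure of the property modulo $t^{k+1}$ is a continuous cocycle with values in $\End(M)\otimes R_\infty/R$. It becomes a coboundary in $\End(M)\otimes R_\infty/R_n$ for large $n$. So we can correct the basis after replacing $U$ by $U_n$.

By induction we obtain a finite free $\cO(\UU_m)$-module with a continuous semilinear action of $\Gamma$. By \eqref{gamma} the action is continuous for the operator norm. On an open subgroup it therefore has the form $\exp(a\cdot\nabla)$, and \eqref{gamma} shows that $\nabla$ is a $t$-connection. Modulo $t$ its eigenvalues are those of $\theta_{\MM/t}$. After passing to some $U_n$ once more, $\MM$ has the form \eqref{locform}.
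\end{proof}

\subsection{Normal bases}

The following lemma is a formal version of the Birkhoff factorization that gives the normalized potentials of \cite{DPW}. Compare also the period maps of \cite{Da}.

\begin{lem}\label{normal}
Let $R_0$ be a smooth $C$-algebra and $R=R_0[[z_1,\dots,z_k]]$. Let $\cE$ be a finite projective $R[[t]]$-module with an integrable $t$-connection relative to $C[[t]]$. Then every horizontal basis of $\cE/(z)\cE$ lifts uniquely to a basis of $\cE$ whose connection matrix is independent of $t$.
\end{lem}

We call such a basis \emph{normal}.

\begin{proof}
Give $z_i$ and $dz_i$ weight one, and give $t$ and forms on $R_0$ weight zero. Contraction with the Euler field shows that the de Rham complex is exact in each positive weight.

In any lift of the given basis, the connection matrix $\omega$ has weight at least one and satisfies $t\,d\omega+\omega\wedge\omega=0$. A change of basis $g$ replaces it by $\omega'=g^{-1}\omega g+t\,g^{-1}dg$. If $g-1$ has lowest term $h$ of weight $n\ge1$, then
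\begin{equation}\label{gauge}
\omega'\equiv\omega+t\,dh\quad\text{modulo terms of weight}>n .
\end{equation}
If $\omega$ and $\omega'$ are both independent of $t$, this forces $dh=0$ and hence $h=0$. This proves uniqueness.

For existence, write $\omega=\omega^0+t\eta$ with $\omega^0$ independent of $t$. Suppose that $\eta$ has weight at least $n\ge1$. The part of weight $n$ of the integrability equation is
\[
(\omega^0\wedge\omega^0)_n+t\,d\omega^0_n+t^2d\eta_n=0 .
\]
So $d\eta_n=0$, and $\eta_n=-dh$ with $h$ of weight $n$. By \eqref{gauge}, the change of basis $1+h$ raises the weight of $\eta$. The product of these changes converges $(z)$-adically to a normal basis.
\end{proof}

\subsection{Lifting a resolution}\label{spread}

Let $X$ be proper and seminormal. By the spreading out theorem of Conrad and Gabber \cite[Corollary 13.16]{BMS}, $X$ is the base change of a proper rigid space $\mathcal X$ over an affinoid subalgebra $A\subset C$. Resolving first $\mathcal X_{red}$ and then the reduced fiber product, we get projective surjections
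\[
\mathcal Y_0\to\mathcal X,\qquad\mathcal Y_1\to\mathcal Y_0\times_{\mathcal X}\mathcal Y_0 .
\]
By generic smoothness \cite[\S 2]{BH}, the $\mathcal Y_i$ are smooth over a non-empty Zariski open subset of $\Spa A$. After enlarging $A$ they are smooth over $A$. Let $f_i:Y_i\to X$ be their base changes to $C$. By Theorem \ref{known}(i) and $v$-descent,
\begin{equation}\label{eq}
\cO_X=\Eq(f_{0*}\cO_{Y_0}\rightrightarrows f_{1*}\cO_{Y_1}).
\end{equation}

\begin{defn}\label{defhiggs}
Put $\Omega^1_h=\Eq(f_{0*}\Omega^1_{Y_0}\rightrightarrows f_{1*}\Omega^1_{Y_1})$. A \emph{Higgs bundle} on $X$ is a vector bundle $E$ with an $\cO_X$-linear map $\theta:E\to E\otimes\Omega^1_h$ such that $\theta\wedge\theta=0$ on $Y_0$.
\end{defn}

The coherent sheaf $\Omega^1_h$ is the sheaf of $h$-differentials of \cite{HJ,Guo}. It agrees with $\Omega^1_X$ on the smooth locus.

A \emph{spread variety} is a smooth variety $Y$ over $X$, given as the base change of a space which is projective over $\mathcal X_{A'}$ and smooth over $A'$, for some affinoid subalgebra $A'\supset A$. Morphisms of spread varieties are likewise required to be defined over some $A'$, and we allow $A'$ to be enlarged. Base change along the continuous map $s:A'\to B$ gives every spread variety a lift $\YY$, functorially in $Y$. The $Y_i$ are spread. So is every point of $X$ or of a spread variety, in a unique way.

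Fix a point $x\in X$. It comes from a section of $\mathcal X_{A'}$ for some $A'$. For a spread variety $Y$, put
\[
Y_{x,n}=Y\times_X\Spec(\cO_{X,x}/\mathfrak m_x^n),\qquad\hat Y_x=\varinjlim_nY_{x,n}.
\]
The preimages of the infinitesimal neighbourhoods of the section are projective $A'$-schemes, and the projective $C$-schemes $Y_{x,n}$ are their base changes. This has two consequences.
\begin{enumerate}
\item[(a)] Every smooth closed subvariety of the fiber $Y_{x,1}$ is spread, because $C$ is the union of its affinoid subalgebras. So is the blow-up of $Y$ in such a subvariety.
\item[(b)] The subspace of $\YY_m$ that lifts $Y_{x,n}$ is the analytification of the constant family $Y_{x,n}\otimes_{C,s}B_m$. Indeed, the map $A'\to B_m$ factors through $s:C\to B_m$. These identifications are compatible with $n$, $m$ and morphisms of spread varieties.
\end{enumerate}

GAGA for vector bundles and for morphisms of coherent sheaves holds on projective $B_m$-schemes, by induction on $m$ from the case of $C$. It applies to $t$-connections too, since these are linear maps on sheaves of first order jets. By (b), a compatible system of $t$-connections on the $\YY_m$ therefore restricts to a locally free $\cO_{\hat Y_x}[[t]]$-module with an integrable $t$-connection relative to $C[[t]]$. This restriction is functorial in $Y$.

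\subsection{The correspondence on seminormal varieties}

Let $\MM$ be a $\BB_{dR}^+$-local system on $X$. For a spread variety $Y$, let $\cE_Y$ be the system of $t$-connections corresponding to $\MM|_Y$ under Proposition \ref{RH}. Let $(E_Y,\theta_Y)$ be its reduction modulo $t$.

\begin{prop}\label{frames}
For every point $x\in X$, the bundles $E_Y|_{\hat Y_x}$ have bases which are compatible with all morphisms of spread varieties.
\end{prop}

\begin{proof}
Fix a basis $b$ of the free $B$-module $\MM_x$. Let $y\in Y$ be a point above $x$. The fiber of $\cE_Y$ at $y$ is $\MM_x$, by functoriality. Lemma \ref{normal} with $R_0=C$ extends $b$ to a unique normal basis $b_y$ of $\cE_Y$ over $\hO_{Y,y}[[t]]$. By (b), morphisms of spread varieties are constant in $t$, so pullback preserves normal bases. Hence the $b_y$ are compatible with pullback. It remains to show that their reductions modulo $t$ are the germs of a basis on $\hat Y_x$. Compatibility of these bases can then be checked on germs.

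On connected components of $Y$ which map to $x$, the constant basis $b$ has this property, so we discard them. Suppose next that the reduced fiber is a simple normal crossings divisor $D=\bigcup D_i$. Each $D_i$ is spread by (a), and its map to $X$ factors through $x$. So $\cE_{D_i}$ is pulled back from $x$, and $b$ is a horizontal basis of it.

Zariski locally, the completion of $\hat Y_x$ along $D_i$ has coordinate ring $\cO(D_i)[[z]]$. By the existence and uniqueness in Lemma \ref{normal}, $b$ extends to a normal basis $b_i$ on this whole completion. Its germ at any $y\in D_i$ is $b_y$, again by uniqueness. Modulo $t$, the bases $b_i$ and $b_j$ thus agree on $nD_i\cap nD_j$ for all $n$. As in the proof of Proposition \ref{flatdesc}, they glue to a basis on each $nD$, and so on $\hat Y_x$.

In general, choose a composite $\pi:Y'\to Y$ of blow-ups in smooth centers above $x$ such that the reduced fiber of $Y'$ has simple normal crossings. By (a), $Y'$ is spread. We have $E_{Y'}=\pi^*E_Y$ and $\pi_*\cO_{Y'}=\cO_Y$. So the theorem on formal functions gives $H^0(\hat Y_x,E_Y)=H^0(\hat Y'_x,E_{Y'})$, and the basis on $\hat Y'_x$ descends to $\hat Y_x$. Its germs are the reductions of the $b_y$, because the maps $\hO_{Y,y}\to\hO_{Y',y'}$ are injective.
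\end{proof}

\begin{thm}\label{simpson}
Let $X$ be proper and seminormal. There is a fully faithful exact tensor functor $\VV_X$ from Higgs bundles on $X$ to $v$-bundles on $X$, with $\VV_X(E,0)=\nu^*E$. It preserves fibers at points and commutes with pullback to $Y_0$. Its essential image contains every $v$-bundle that lifts to a $\BB_{dR}^+$-local system.
\end{thm}

\begin{proof}
Let $(E,\theta)$ be a Higgs bundle and put $V_0=\VV(f_0^*(E,\theta))$. By Proposition \ref{RH}, the two pullbacks of $V_0$ to $Y_1$ are identified. Since points are spread, the fiber of $V_0$ at a point above $x$ is canonically $E_x$, and the identification on $Y_1$ is the identity on these fibers. By Lemma \ref{points} it descends to $Y_0\times_XY_0$ and satisfies the cocycle condition. Let $\VV_X(E,\theta)$ be the resulting $v$-bundle on $X$.

On both sides, morphisms on $X$ are the morphisms on $Y_0$ whose two pullbacks to $Y_1$ agree. For $v$-bundles this is $v$-descent, and for Higgs bundles it follows from \eqref{eq}. So $\VV_X$ is fully faithful. Its other formal properties follow from those of $\VV$.

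Now let $V=\MM/t$. Consider the coherent sheaf
\[
E=\Eq(f_{0*}E_{Y_0}\rightrightarrows f_{1*}E_{Y_1}).
\]
Completion at a point $x$ is exact. By the theorem on formal functions and Proposition \ref{frames}, the completion of this diagram is a direct sum of $r$ copies of the completion of the diagram in \eqref{eq}, where $r$ is the rank of $V$. So $E^\wedge_x$ is free over $\hO_{X,x}$, on the basis given by Proposition \ref{frames}. Hence $E$ is a vector bundle and the maps $f_i^*E\to E_{Y_i}$ are isomorphisms.

Both pullbacks of $\theta_{Y_0}$ to $Y_1$ equal $\theta_{Y_1}$. By the projection formula, $\theta_{Y_0}$ is therefore a section $\theta$ of $\mathcal End(E)\otimes\Omega^1_h$. The $v$-bundles $\VV_X(E,\theta)$ and $V$ have the same pullback to $Y_0$ and the same gluing isomorphism on $Y_1$. So they are isomorphic.
\end{proof}

The functor $\VV_X$ is not essentially surjective in general. A preimage of the $v$-bundle in Example \ref{cone} would have zero Higgs field, and we saw that this is impossible.

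\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{liftrep} and Theorem \ref{simpson}, every $V_\rho$ lies in the essential image of $\VV_X$. Define $\HH$ by
\[
\VV_X(\HH(\rho))=V_\rho .
\]
It is a fully faithful tensor functor by Theorem \ref{known}(ii). It is exact, because $\HH(\rho)$ and $V_\rho$ have the same fibers.

For $E\in\Bps(X)$ we have $V_{DW(E)}=\nu^*E=\VV_X(E,0)$, so $\HH(DW(E))\cong(E,0)$. Conversely, if $\HH(\rho)=(E,0)$, then $V_\rho=\nu^*E$. By Corollary \ref{ps}, $E\in\Bps(X)$ and $\rho\cong DW(E)$. This proves (i).

Compatibility with pullback to $Y_0$ holds by construction. Finally let $X$ be normal. Mann and Werner prove that a $v$-bundle on a proper normal variety comes from a representation as soon as its pullback along a proper surjection does \cite[Theorem 0.1]{MW}. Applying this to $\VV_X(E,\theta)$ and $f_0$ gives (ii).
\end{proof}

\end{document}
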